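\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Dy}{\mathbb D}
\newcommand{\U}{\mathcal U}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}{\smallbreak}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\wLim}{wLim}
\DeclareMathOperator*{\wlim}{wlim}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that, in a superreflexive Banach space, every nonlinear contraction semigroup on a closed
convex set is given by the exponential formula of an accretive operator satisfying the range
condition, and that the semigroups generated by $m$-accretive operators are exactly the contraction
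semigroups on nonexpansive retracts. No smoothness is required of the given norm. Both results hold,
more generally, in reflexive spaces having an equivalent asymptotically uniformly smooth norm.
\end{abstract}

\title[The nonlinear Hille--Yosida theorem]{Limits of products of nonexpansive mappings and the
nonlinear Hille--Yosida theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By the theorem of Crandall-Liggett \cite{CL71a}, an accretive operator $A$ satisfying the range
condition in a Banach space $X$ gives rise to a contraction semigroup through the
\textit{exponential formula}
\begin{equation}\label{exp}
S(t)x=\lim_{n\to\infty}\Bigl(I+\frac tn A\Bigr)^{-n}x .
\end{equation}
The \textit{generation problem} asks in which spaces every contraction semigroup on a closed convex
set is of this form (see \cite{CL71b} and the introduction of \cite{HJ88}). It was solved
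affirmatively by K\=omura \cite{Kom69} in Hilbert spaces, by Crandall-Liggett \cite{CL71b} in finite
dimension, by Baillon \cite{Bai78} in uniformly smooth spaces, and by Reich \cite{Rei80} in reflexive
spaces with a uniformly G\^ateaux differentiable norm; see also \cite{HJ88,Kob87}. In the last class
of spaces, Reich \cite{Rei81} obtained a \textit{nonlinear Hille--Yosida theorem}: the semigroups
generated by $m$-accretive operators are the contraction semigroups on nonexpansive retracts of $X$.
In infinite dimension, all these results depend on the differentiability of the given norm.
Renorming does not help, since it destroys the contraction property. As far as we know, the
generation problem has remained open for uniformly convex spaces, and even for $\ell_2$ with an
arbitrary equivalent norm.
\ps
We solve it under the following assumption, which involves only the topology of $X$:
\begin{equation}\tag{H}
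X\text{ is reflexive and has an equivalent asymptotically uniformly smooth norm.}
\end{equation}
All superreflexive spaces, hence all uniformly convex spaces, satisfy (H), and so do some spaces
which are not superreflexive (Section 2). Under (H), we prove that every contraction semigroup on a
closed convex set is given by (\ref{exp}) (Theorem \ref{gen} and Corollary \ref{convex}), and that
the nonlinear Hille--Yosida theorem holds (Theorem \ref{HY}).
\ps
The proof shares its use of weak cluster points with the work of Garc\'\i a-Lassonde \cite{GL12} on lower limits of
maximal monotone operators. They identify the limit operator through approximate resolvent equations,
take weak cluster points of the solutions, and use a convex function, the Fitzpatrick function, to
bound what is missing for strong convergence. Maximality follows when nothing is missing, and their
example of two alternating operators shows that this is not automatic. The same obstacle is met in
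the generation problem: without smoothness, the resolvents of $(I-S(t))/t$ need not converge as
$t\to0$, even in dimension three \cite{CL71b}.
\ps
We therefore modify the approximations. We interlace finitely many time scales, each of which
governs a small proportion of the time, and we take weak cluster points one scale after another.
Our convex function is built from the equivalent norm, and the resulting inequality
(Lemma \ref{conc}) is a form of the concentration inequality of Kalton-Randrianarivony \cite{KR08}.
It does not give strong convergence, but it divides the error in the semigroup law by two, uniformly
on the set. By iteration, every approximate semigroup is close to a true one (Theorem \ref{stab}).
This stability theorem produces the resolvents of the generator (Section 4). A similar iteration
produces a retraction onto the closure of the domain of an $m$-accretive operator (Section 5).
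\ps
We do not know whether reflexivity alone is enough. In particular, our results contain those of
\cite{Bai78} on the existence of a generator for contraction semigroups, but not those of
\cite{Rei80,Rei81}. For the fixed point property of nonexpansive mappings, the case of all reflexive
spaces was recently settled in \cite{OAI26}; that result is not used here.

\section{Accretive operators and asymptotically smooth spaces}

Let $X\ne\{0\}$ be a real Banach space. An \textit{operator} is a nonempty subset
$A\subset X\times X$, with domain $\Dom A$ and range $\Ran A$. We say that $A$
\ps
$\bullet$ is \textit{accretive} if $\|y-y'\|\le\|y-y'+\ld(v-v')\|$ for all $(y,v),(y',v')\in A$ and
$\ld>0$,
\ps
$\bullet$ satisfies the \textit{range condition} if $\overline{\Dom A}\subset\Ran(I+\ld A)$ for all
$\ld>0$,
\ps
$\bullet$ is \textit{$m$-accretive} if it is accretive and $\Ran(I+\ld A)=X$ for all $\ld>0$.
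\ps
A \textit{contraction semigroup} on a nonempty closed set $C\subset X$ is a family of nonexpansive
mappings $S(t):C\to C$, $t\ge0$, such that $S(0)=I$, $S(t+s)=S(t)S(s)$, and $t\mapsto S(t)x$ is
continuous for every $x\in C$. We say that $A$ \textit{generates} $S$ if $A$ is accretive, satisfies
the range condition, $\overline{\Dom A}=C$, and (\ref{exp}) holds for all $x\in C$ and $t\ge0$.
A subset $C$ of $D\subset X$ is a \textit{nonexpansive retract} of $D$ if some nonexpansive
$R:D\to C$ fixes every point of $C$.

\begin{theo}[Crandall-Liggett \cite{CL71a}]\label{CL}
Let $A$ be accretive and satisfy the range condition. The resolvents $(I+\ld A)^{-1}$ are
single-valued and nonexpansive, they converge pointwise to the identity on $\overline{\Dom A}$ as
$\ld\to0$, and $A$ generates a contraction semigroup on $\overline{\Dom A}$.
\end{theo}

Given a contraction semigroup $S$ on $C$, we shall recognize that $y\in C$ is the value at $z\in X$ of
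a resolvent of index $\ld>0$ by the inequality
\begin{equation}\label{test}
\|S(t)x-y\|\le e^{-t/\ld}\|x-y\|+\frac1\ld\int_0^t e^{-(t-s)/\ld}\|S(s)x-z\|\,ds,
\quad\forall x\in C,\ t\ge0 .
\end{equation}
Put $v=(z-y)/\ld$. With $x=y$, (\ref{test}) gives $\|S(t)y-y\|\le t\|v\|+o(t)$ as $t\to0$. Since
$\|S(t)y-y\|\le n\|S(t/n)y-y\|$, we see that (\ref{test}) implies
\begin{equation}\label{lip}
\|S(t)y-y\|\le t\|v\|,\quad\forall t\ge0 .
\end{equation}
The next proposition is valid in any Banach space. Its proof follows the classical estimates of
\cite{CL71a,Miy71}.

\begin{prop}\label{crit}
Let $S$ be a contraction semigroup on $C$ and let $D\supset C$ be convex. Suppose that
$J_\ld:D\to C$, $\ld>0$, are nonexpansive mappings such that, whenever $y=J_\ld z$ and
$v=(z-y)/\ld$,
\begin{enumerate}
\item inequality (\ref{test}) holds,
\item $J_\sigma(y+\sigma v)=y$ for $0<\sigma<\ld$.
\end{enumerate}
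Then the operator $A=\{(J_\ld z,(z-J_\ld z)/\ld):z\in D,\ \ld>0\}$ generates $S$, and
$D\subset\Ran(I+\ld A)$ for all $\ld>0$.
\end{prop}

\begin{proof}
Let $(y,v),(y',v')\in A$. By (2), the convex function $\sigma\mapsto\|y-y'+\sigma(v-v')\|$ is at
least $\|y-y'\|$ for small $\sigma>0$, hence for all $\sigma>0$. So $A$ is accretive. By definition,
$D\subset\Ran(I+\ld A)$ and $(I+\ld A)^{-1}=J_\ld$ on $D$.

For $z\in C$, apply (\ref{test}) with $x=z$ and $t=\ld$. This gives
$$
(1-e^{-1})\|z-J_\ld z\|\le2\max_{0\le s\le\ld}\|S(s)z-z\|,
$$
so $J_\ld z\to z$ as $\ld\to0$. Hence $\overline{\Dom A}=C$.

Fix $(y,v)\in A$ and $\ld>0$. Set $a_k(t)=\|S(t)y-J_\ld^ky\|$ for $t\ge0$ and
$p_k(t)=(k\ld-t)^2+k\ld^2$ for $t\in\R$. We show that $a_k(t)^2\le\|v\|^2p_k(t)$. For $k=0$ this is
(\ref{lip}). By accretivity $\|J_\ld y-y\|\le\ld\|v\|$, so $a_k(0)\le k\ld\|v\|$. Now (\ref{test})
with $x=y$ and $z=J_\ld^{k-1}y$, together with Jensen's inequality, yields
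$$
a_k(t)^2\le e^{-t/\ld}k^2\ld^2\|v\|^2+\frac1\ld\int_0^te^{-s/\ld}a_{k-1}(t-s)^2\,ds .
$$
A direct computation gives $\frac1\ld\int_0^\infty e^{-s/\ld}p_{k-1}(t-s)\,ds=p_k(t)$. The part of
this integral over $s>t$ equals $e^{-t/\ld}p_k(0)\ge e^{-t/\ld}k^2\ld^2$. This completes the
induction. In particular, $\|S(t)y-J_{t/n}^ny\|\le t\|v\|/\sqrt n$. Thus (\ref{exp}) holds on
$\Dom A$, and it extends to $C$ because all the mappings are nonexpansive.
\end{proof}

A norm $|\cdot|$ on $X$ is \textit{asymptotically uniformly smooth} (see, e.g., \cite{JLPS02}) if for
every $\eps>0$ there is $\tau>0$ with the following property: for each $x$ with $|x|=1$, there is a
closed subspace $Y$ of finite codimension such that
\begin{equation}\label{aus}
|x+u|\le1+\eps|u|,\quad\forall u\in Y\text{ with }|u|\le\tau .
\end{equation}

\noindent\textit{Example.}
A uniformly smooth norm satisfies (\ref{aus}), with $Y$ the kernel of its derivative at $x$. Every
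superreflexive space has an equivalent uniformly smooth norm (Enflo \cite{Enf72}), so it satisfies
(H). Any $\ell_p$-sum of a sequence of finite-dimensional spaces, $1<p<\infty$, also satisfies (H),
although $(\sum_n\ell_1^n)_{\ell_2}$, for instance, is not superreflexive.
\ps
We fix a free ultrafilter $\U$ on $\N$. Limits with respect to the integer variables $k,k_1,k_2,\dots$
are taken along $\U$.

\begin{lemma}\label{smooth}
Let $|\cdot|$ be asymptotically uniformly smooth, let $\eps>0$, and set $\psi(x)=\max(|x|,\eps)$.
There is $\gamma>0$ such that, for every $x\in X$ and every bounded sequence $\{u_k\}$ converging
weakly to $0$ along $\U$ with $\ell:=\lim_k|u_k|<\gamma$,
$$
\lim_k\psi(x+u_k)\le\psi(x)+\eps\ell .
$$
\end{lemma}

\begin{proof}
Take $\gamma=\eps\tau$, with $\tau$ as in (\ref{aus}). Suppose first that $|x|\ge\eps$. Let $Y$ be
associated with $x/|x|$, and let $P$ be a bounded projection onto $Y$. As $I-P$ has finite rank,
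$\lim_k|u_k-Pu_k|=0$. Applying (\ref{aus}) to $Pu_k/|x|$, we get $\lim_k|x+u_k|\le|x|+\eps\ell$.
If $|x|<\eps$, then $x$ is a convex combination of two vectors of norm $\eps$, so
$\lim_k|x+u_k|\le\eps+\eps\ell$.
\end{proof}

\section{Limits of products of nonexpansive mappings}

In this section $X$ satisfies (H). Write $\kappa=(k_1,\dots,k_N)$ for the elements of $\N^N$. For a
bounded $g:\N^N\to\R$, set
$$
\Lim g=\lim_{k_1}\cdots\lim_{k_N}g(\kappa).
$$
This is the limit of $g$ along an ultrafilter on $\N^N$. For a bounded $F:\N^N\to X$, reflexivity
allows us to define the successive weak cluster points
$$
F_N=F,\qquad F_{i-1}(k_1,\dots,k_{i-1})=\wlim_{k_i}F_i(k_1,\dots,k_i),\qquad \wLim F=F_0\in X,
$$
where $\wlim$ is the weak limit along $\U$. The map $\wLim$ is linear, $\wLim F$ lies in the closed
convex hull of the values of $F$, and $\|\wLim F\|\le\Lim\|F\|$. Both limits depend only on the values
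at those $\kappa$ for which $k_1$ is large and each $k_{i+1}$ is large in terms of $k_1,\dots,k_i$.
\ps
The following lemma measures how far $F$ is from converging strongly to $F_0$; compare
\cite[Lemma 3.1]{GL12} and \cite{KR08}.

\begin{lemma}\label{conc}
There is $\delta\in(0,1)$, depending only on $X$, with the following property. Let $F:\N^N\to X$ be
bounded, let $c>0$, and let $c_1,\dots,c_N$ satisfy
$$
\Lim\|F_i-F_{i-1}\|\le c_i\le\delta c\quad(1\le i\le N),\qquad c_1+\dots+c_N\le c .
$$
Then $\Lim\|F-F_0\|\le c/8$.
\end{lemma}

\begin{proof}
By homogeneity we may take $c=1$. Let $|\cdot|$ be asymptotically uniformly smooth with
$\|\cdot\|\le|\cdot|\le b\|\cdot\|$. Put $\eps=1/(8+8b)$, take $\psi$ and $\gamma$ from
Lemma \ref{smooth}, and choose $\delta<\min(1,\gamma/b)$.

For fixed $k_1,\dots,k_{i-1}$, the vectors $F_i-F_{i-1}$ converge weakly to $0$ with respect to $k_i$.
The function $\ell=\lim_{k_i}|F_i-F_{i-1}|$ satisfies $\Lim\ell\le bc_i<\gamma$, so $\ell<\gamma$ on a
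member of the ultrafilter. There we apply Lemma \ref{smooth} with $x=F_{i-1}-F_0$, and we obtain
$$
\Lim\psi(F_i-F_0)\le\Lim\psi(F_{i-1}-F_0)+\eps bc_i .
$$
Summation gives $\Lim\|F-F_0\|\le\psi(0)+\eps b=1/8$.
\end{proof}

We fix once and for all $q=2^{-m}\le\delta$, with $m\in\N$, and $N\ge2$ such that $(1-q)^{N-1}\le q$.
The weights
\begin{equation}\label{weights}
w_i=q(1-q)^{i-1}\quad(1\le i<N),\qquad w_N=(1-q)^{N-1}
\end{equation}
are at most $\delta$, and their sum is $1$.
\ps
Let $D\subset X$ be closed and convex, and let $R:D\to C$ be a nonexpansive retraction onto a nonempty
set $C\subset D$. Then $C$ is closed. Denote by $\Dy$ the set of positive dyadic rationals.
A \textit{scheme} on $C$ is a family $U=(U_t)_{t\in\Dy}$ of nonexpansive mappings $U_t:C\to C$.
If $\pi$ is a partition of $[0,t)$ into consecutive intervals of lengths $t_1,\dots,t_p\in\Dy$, we put
$U_\pi=U_{t_p}\cdots U_{t_1}$. The \textit{defect} of $U$ is
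$$
\df U=\sup\,\{\,\|U_\pi x-U_tx\|/t\ :\ x\in C,\ t\in\Dy,\ \pi\text{ a partition of }[0,t)\,\}.
$$
Thus $\df U=0$ means that $U_{t+s}=U_sU_t$ for all $s,t\in\Dy$.

Subdividing one interval of $\pi$, of length $s$, changes $U_\pi x$ by at most $s\df U$, because the
subsequent factors are nonexpansive. Let $\pi,\pi'$ be two partitions of $[0,t)$, and let $h$ be the
measure of the part of $[0,t)$ not covered by their common intervals. Passing through their common
refinement, we get
\begin{equation}\label{two}
\|U_\pi x-U_{\pi'}x\|\le2h\df U,\quad\forall x\in C .
\end{equation}

We now define the interlaced partitions. Call \textit{$k$-cell} an interval $[j2^{-k},(j+1)2^{-k})$,
and call \textit{head} of this cell the interval $[j2^{-k},(j+q)2^{-k})$, which is a $(k+m)$-cell.
Say that $\kappa\in\N^N$ is \textit{admissible} for $t\in\Dy$ if $2^{k_1}t$ is an integer and
$k_{i+1}\ge k_i+m$ for all $i<N$. For such a $\kappa$, the partition $\pi(\kappa,t)$ is built in $N$
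stages, starting from $G_0=[0,t)$:
\ps
$\bullet$ at stage $i<N$, cut $G_{i-1}$ into $k_i$-cells, put their heads into the partition, and call
$G_i$ what is left;
\ps
$\bullet$ at stage $N$, cut $G_{N-1}$ into $k_N$-cells and put all of them into the partition.
\ps\noindent
Admissibility ensures that $G_{i-1}$ is a union of $k_i$-cells. The intervals chosen at stage $i$ have
total length $w_it$, and all intervals have length at most $2^{-k_1}$. Set
$U_{\kappa,t}=U_{\pi(\kappa,t)}$, and $U_{\kappa,t}=U_t$ if $\kappa$ is not admissible. The
construction is the same in every $k_1$-cell, so
\begin{equation}\label{per}
U_{\kappa,t+s}=U_{\kappa,s}U_{\kappa,t}\quad\text{if $\kappa$ is admissible for $t$ and for $s$.}
\end{equation}

If $\df U<\infty$, then $\kappa\mapsto U_{\kappa,t}x$ is bounded, and we may define
\begin{equation}\label{hat}
\widehat U_tx=R\bigl(\wLim U_{\kappa,t}x\bigr).
\end{equation}
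For two such schemes $U,U'$ and for $x,x',y\in C$, we have
\begin{equation}\label{transfer}
\|\widehat U_tx-\widehat U'_tx'\|\le\Lim\|U_{\kappa,t}x-U'_{\kappa,t}x'\|,\qquad
\|\widehat U_tx-y\|\le\Lim\|U_{\kappa,t}x-y\| .
\end{equation}
In particular, $\widehat U$ is a scheme on $C$.

\begin{prop}\label{half}
Let $U$ be a scheme on $C$ with $d=\df U<\infty$. Then $\df\widehat U\le d/2$, and
$\|\widehat U_tx-U_tx\|\le dt$ for all $x\in C$ and $t\in\Dy$.
\end{prop}

\begin{proof}
The second assertion follows from (\ref{transfer}) with $y=U_tx$. For the first, we may suppose
$d>0$. Fix $x$ and $t$, and let $F(\kappa)=U_{\kappa,t}x$.

Let $\kappa,\kappa'$ be admissible and differ only in the $i$th entry. The stages before $i$ are the
same for both. Let $H$ be the union of the intervals chosen at stage $i$ for $\kappa$ or for
$\kappa'$. Its measure is at most $2w_it$. If $i<N$, then $H$ is a union of $k_{i+1}$-cells, and the
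later stages act separately in each $k_{i+1}$-cell. Hence, for every $i\le N$, the partitions
$\pi(\kappa,t)$ and $\pi(\kappa',t)$ have the same intervals outside $H$. By (\ref{two}),
$$
\|F(\kappa)-F(\kappa')\|\le4w_i\,dt .
$$
Take weak limits in $k_N,\dots,k_{i+1}$, and then in $k_i'$. This gives
$\Lim\|F_i-F_{i-1}\|\le4w_i\,dt$. Lemma \ref{conc}, with $c=4dt$, yields $\Lim\|F-F_0\|\le dt/2$.
Since $R$ is nonexpansive and fixes $F(\kappa)$, we obtain
\begin{equation}\label{noise}
\Lim\|U_{\kappa,t}x-\widehat U_tx\|\le dt/2,\quad\forall x\in C,\ t\in\Dy .
\end{equation}

Now let $\pi$ be a partition of $[0,t)$ with lengths $t_1,\dots,t_p$. Put $x_0=x$ and
$x_j=\widehat U_{t_j}x_{j-1}$. If $\kappa$ is admissible for $t_1,\dots,t_p$, then (\ref{per}) gives
$$
\|U_{\kappa,t}x-x_p\|\le\sum_{j=1}^p\|U_{\kappa,t_j}x_{j-1}-\widehat U_{t_j}x_{j-1}\| .
$$
By (\ref{noise}), $\Lim\|U_{\kappa,t}x-x_p\|\le dt/2$. As $x_p=\widehat U_\pi x\in C$,
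(\ref{transfer}) shows that $\|\widehat U_tx-\widehat U_\pi x\|\le dt/2$.
\end{proof}

Iteration of this step gives the stability theorem on which Section 4 rests.

\begin{theo}\label{stab}
Let $X$ satisfy {\rm(H)}, let $C$ be a nonexpansive retract of a closed convex set $D\subset X$, and
let $U$ be a scheme on $C$ with finite defect. Define $U^{[0]}=U$ and $U^{[j+1]}=\widehat{U^{[j]}}$.
Then $T_tx=\lim_{j\to\infty}U^{[j]}_tx$ exists in norm, the mappings $T_t:C\to C$ are nonexpansive,
and
$$
T_{t+s}=T_sT_t,\qquad\|T_tx-U_tx\|\le2t\df U,\qquad\forall x\in C,\ s,t\in\Dy .
$$
\end{theo}

\begin{proof}
By Proposition \ref{half}, $\df U^{[j]}\le2^{-j}\df U$ and
$\|U^{[j+1]}_tx-U^{[j]}_tx\|\le2^{-j}t\df U$. So the limit exists and satisfies the stated estimate.
The semigroup law follows by letting $j\to\infty$ in
$\|U^{[j]}_sU^{[j]}_tx-U^{[j]}_{t+s}x\|\le2^{-j}(t+s)\df U$.
\end{proof}

\section{Application 1: the generation problem}

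The resolvent $(I+\ld A)^{-1}z$ of a generator should be the rest point of the equation
$u'+Au+(u-z)/\ld\ni0$. We do not have $A$, but we can alternate the given semigroup with the flow of
the last term. Theorem \ref{stab} turns this splitting into a true semigroup. Since the same partitions
are used for all $z$ and $\ld$, the rest points fit together.

\begin{theo}\label{gen}
Let $X$ satisfy {\rm(H)}, let $C$ be a nonexpansive retract of a closed convex set $D\subset X$, and
let $S$ be a contraction semigroup on $C$. Then $S$ is generated by an accretive operator $A$ such
that $D\subset\Ran(I+\ld A)$ for all $\ld>0$.
\end{theo}

\begin{proof}
Let $R:D\to C$ be a nonexpansive retraction. For $\ld>0$ and $z\in D$, define
$$
K_tx=e^{-t/\ld}x+(1-e^{-t/\ld})z,\qquad U_t=RK_tS(t):C\to C .
$$
We shall construct mappings $J_\ld$ satisfying the assumptions of Proposition \ref{crit}.
\ps
\textit{Step 1: invariant sets on which $U$ has finite defect.}
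Fix $a\in C$, and set
$$
\rho(x)=\int_0^1\|x-S(s)a\|\,ds\quad(x\in X),\qquad L=2\max_{0\le s\le1}\|S(s)a-a\| .
$$
The function $\rho$ is convex and continuous. Moreover, $\rho(Rx)\le\rho(x)$ for $x\in D$, and
$\|x-x'\|\le\rho(x)+\rho(x')$ for $x,x'\in X$. We claim that
\begin{equation}\label{rho}
\rho(S(t)x)\le\rho(x)+Lt,\quad\forall x\in C,\ t\ge0 .
\end{equation}
It is enough to consider $t\le1$. For $s\in[t,1]$ we have $\|S(t)x-S(s)a\|\le\|x-S(s-t)a\|$. For
$s\in[0,t]$ we have $\|S(t)x-S(s)a\|\le\|x-a\|+L/2$. Finally, $\|x-S(s)a\|\ge\|x-a\|-L/2$ for
$s\in[1-t,1]$. Integration gives (\ref{rho}).

For $r\ge\rho(z)+\ld L$, let $D_r=\{x\in D:\rho(x)\le r\}$ and $C_r=C\cap D_r$. Then $D_r$ is closed
and convex, and $R$ retracts it onto $C_r$. If $x\in C_r$, then, since
$te^{-t/\ld}\le\ld(1-e^{-t/\ld})$,
$$
\rho(U_tx)\le e^{-t/\ld}(r+Lt)+(1-e^{-t/\ld})\rho(z)\le r .
$$
So $U$ is a scheme on $C_r$. For $x\in C_r$, we also have
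$$
\|U_tx-S(t)x\|\le(1-e^{-t/\ld})\bigl(r+Lt+\rho(z)\bigr)\le Mt,\qquad M:=L+(r+\rho(z))/\ld .
$$
As $S$ is a contraction semigroup, it follows that $\|U_\pi x-S(t)x\|\le Mt$ for every partition $\pi$
of $[0,t)$. Thus the defect of $U$ on $C_r$ is at most $2M$.

Apply Theorem \ref{stab} on each $C_r$. Formula (\ref{hat}) does not involve $r$, so the schemes
obtained for different values of $r$ extend one another. In this way, the iterates $U^{[j]}$ and their
limit $T=T^{\ld,z}$ are defined on all of $C$, and $T_{t+s}=T_sT_t$. The inequalities (\ref{transfer})
remain valid for these iterates, including those built from two different pairs $(\ld,z)$.
\ps
\textit{Step 2: definition of $J_\ld$.}
Let $U'$ be the scheme associated with $(\ld,z')$, where $z'\in D$. Then
\begin{equation}\label{first}
\|U_tx-U'_tx'\|\le e^{-t/\ld}\|x-x'\|+(1-e^{-t/\ld})\|z-z'\|,\quad\forall x,x'\in C,\ t\in\Dy .
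\end{equation}
If two schemes satisfy (\ref{first}), then so do their products $U_\pi$, $U'_\pi$ over any partition
$\pi$ of $[0,t)$. By (\ref{transfer}) and induction, (\ref{first}) holds for $U^{[j]}$ and
$(U')^{[j]}$, and hence for $T^{\ld,z}$ and $T^{\ld,z'}$.

Taking $z'=z$, we see that the $T^{\ld,z}_t$ are commuting strict contractions of the complete set $C$.
They have a unique common fixed point, which we call $J_\ld z$. With $x=J_\ld z$ and $x'=J_\ld z'$,
(\ref{first}) shows that $J_\ld:D\to C$ is nonexpansive.
\ps
\textit{Step 3: inequality (\ref{test}).}
For $x,x'\in C$,
$$
\|U_tx'-S(t)x\|\le e^{-t/\ld}\|x'-x\|+(1-e^{-t/\ld})\|S(t)x-z\| .
$$
Hence, for a partition $\pi$ with endpoints $0=s_0<\dots<s_p=t$,
$$
\|U_\pi x'-S(t)x\|\le e^{-t/\ld}\|x'-x\|
+\frac1\ld\sum_{i=1}^p\int_{s_{i-1}}^{s_i}e^{-(t-s)/\ld}\|S(s_i)x-z\|\,ds .
$$
The mesh of $\pi(\kappa,t)$ is at most $2^{-k_1}$, and $s\mapsto S(s)x$ is continuous. So
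(\ref{transfer}) gives, for $V=U^{[1]}$,
\begin{equation}\label{second}
\|V_tx'-S(t)x\|\le e^{-t/\ld}\|x'-x\|+\frac1\ld\int_0^te^{-(t-s)/\ld}\|S(s)x-z\|\,ds .
\end{equation}
If a scheme $V$ satisfies (\ref{second}) for all $x,x'\in C$ and $t\in\Dy$, then so do the products
$V_\pi$, and therefore so does $\widehat V$. Consequently, (\ref{second}) holds for $V=T^{\ld,z}$.
Taking $x'=J_\ld z$, we get (\ref{test}) for $t\in\Dy$, and then for all $t\ge0$ by continuity.
\ps
\textit{Step 4: the resolvent identity.}
Let $y=J_\ld z$, $v=(z-y)/\ld$ and $0<\sigma<\ld$. The point $z'=y+\sigma v$ lies in $D$. Let $K'$,
$U'$ and $T'$ be associated with $(\sigma,z')$, and put $\nu=1/\sigma-1/\ld$. We have
$$
K_tx-y=e^{-t/\ld}(x-y)+\Bigl(\int_0^te^{-s/\ld}ds\Bigr)v,
$$
and the same formula holds for $K'_t$ with $\sigma$ in place of $\ld$. Since
$|e^{-s/\ld}-e^{-s/\sigma}|\le\nu s$, it follows that
$$
\|K_tx-y\|\le\|x-y\|+t\|v\|,\qquad\|K_tx-K'_tx\|\le\nu\bigl(t\|x-y\|+t^2\|v\|/2\bigr).
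$$
By Step 3 and (\ref{lip}), $\|S(t)x-y\|\le\|x-y\|+t\|v\|$ for $x\in C$. Therefore, for all $x,x'\in C$
and $t\in\Dy$,
\begin{align}
\|U_tx-y\|&\le\|x-y\|+2t\|v\|,\label{third}\\
\|U_tx-U'_tx'\|&\le\|x-x'\|+\nu\bigl(t\|x-y\|+2t^2\|v\|\bigr).\label{fourth}
\end{align}
This pair of inequalities passes to products. That is clear for (\ref{third}). For (\ref{fourth}), a
step of length $t$ followed by a step of length $s$ produces, by (\ref{third}), an error of at most
$\nu$ times
$$
t\|x-y\|+2t^2\|v\|+s\bigl(\|x-y\|+2t\|v\|\bigr)+2s^2\|v\|\le(t+s)\|x-y\|+2(t+s)^2\|v\| .
$$
By (\ref{transfer}) and induction, (\ref{third}) and (\ref{fourth}) hold for all the iterates, and so
for $T$ and $T'$. Take $x=x'=y$ in (\ref{fourth}). As $T_ty=y$, we get
$\|y-T'_ty\|\le2\nu t^2\|v\|$. By the semigroup law,
$$
\|y-T'_ty\|\le2^j\|y-T'_{2^{-j}t}\,y\|\le2^{1-j}\nu t^2\|v\|,\quad\forall j\in\N .
$$
Thus $T'_ty=y$, that is, $J_\sigma(y+\sigma v)=y$. Proposition \ref{crit} now completes the proof.
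\end{proof}

The case $D=C$, $R=I$ is the solution of the generation problem.

\begin{cor}\label{convex}
Let $X$ be superreflexive or, more generally, satisfy {\rm(H)}. Every contraction semigroup on a
closed convex subset of $X$ is given by the exponential formula (\ref{exp}) for some accretive
operator satisfying the range condition.
\end{cor}

\noindent\textit{Example.}
For nonsmooth norms the generator need not be unique, as was already observed in \cite{CL71a}. Give
$\R^2$ the maximum norm, let $C$ be the diagonal, and for $\theta\in[0,1]$ let
$P_\theta(a,b)=(\theta a+(1-\theta)b)\,(1,1)$. Every resolvent of $A_\theta=C\times\ker P_\theta$
equals $P_\theta$, which is nonexpansive. So the $A_\theta$ are distinct $m$-accretive operators, and
each of them generates the identity semigroup on $C$.

\section{Application 2: the Hille--Yosida theorem}

With $D=X$, Theorem \ref{gen} provides an $m$-accretive generator for every contraction semigroup on
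a nonexpansive retract of $X$. For the converse, we need a nonexpansive retraction onto
$\overline{\Dom A}$ when $A$ is $m$-accretive. The natural candidate is the limit of the resolvents as
$\ld\to0$, but a weak cluster point of these resolvents is only known to lie in the closed convex hull
of $\Dom A$. Once more, the remedy is to combine several scales.

\begin{prop}\label{retract}
Let $X$ satisfy {\rm(H)} and let $C\subset X$ be nonempty and closed. Suppose that $Q_k:X\to C$,
$k\in\N$, are nonexpansive mappings such that $Q_ka\to a$ for every $a\in C$. Then $C$ is a
nonexpansive retract of $X$.
\end{prop}

\begin{proof}
Let $q$, $N$ and $w_i$ be as in (\ref{weights}). For $x\in X$ and $\kappa\in\N^N$, define points of $C$
by
$$
y_1=Q_{k_1}x,\qquad y_i=Q_{k_i}\bigl((1-q)y_{i-1}+qx\bigr)\quad(2\le i\le N).
$$
These points are bounded with respect to $\kappa$, and they are nonexpansive functions of $x$. Put
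$F(\kappa)=y_N$ and $Px=\wLim F$. Then $P:X\to X$ is nonexpansive.

For $a\in C$, we have $Q_ka\to a$, so induction on $i$ gives $\Lim\|y_i-a\|\le\|x-a\|$. Hence
$\|Px-a\|\le\|x-a\|$, and $P$ fixes every point of $C$. Setting $d=\dist(x,C)$, we also get
\begin{equation}\label{near}
\Lim\|y_i-x\|\le2d,\qquad\|Px-x\|\le2d .
\end{equation}

We claim that $\dist(Px,C)\le d/2$. We may suppose $d>0$. Define $\Gamma_N=I$ and
$$
\Gamma_{i-1}(y)=\wlim_k\Gamma_i\bigl(Q_k((1-q)y+qx)\bigr),\qquad y\in X,\ 2\le i\le N .
$$
Then $\Gamma_i$ is Lipschitz with constant $(1-q)^{N-i}$, and $F_i=\Gamma_i(y_i)$ for $i\ge1$.

Let $i\ge2$ and fix $k_1,\dots,k_{i-1}$. Since $y_{i-1}\in C$, we have $Q_ky_{i-1}\to y_{i-1}$, so
$\lim_{k_i}\|y_i-y_{i-1}\|\le q\|x-y_{i-1}\|$. Thus
$$
\lim_{k_i}\|F_i-\Gamma_i(y_{i-1})\|\le q(1-q)^{N-i}\|x-y_{i-1}\| .
$$
By weak lower semicontinuity, the same bound holds for $\|F_{i-1}-\Gamma_i(y_{i-1})\|$. Together with
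(\ref{near}), this gives $\Lim\|F_i-F_{i-1}\|\le4dw_{N+1-i}$. For $i=1$, comparison with $\Gamma_1(x)$
gives in the same way $\Lim\|F_1-F_0\|\le4dw_N$. Lemma \ref{conc}, with $c=4d$, yields
$\Lim\|F-Px\|\le d/2$. The claim follows, because $F$ takes its values in $C$.

By the claim and (\ref{near}), $\dist(P^jx,C)\le2^{-j}d$ and $\|P^{j+1}x-P^jx\|\le2^{1-j}d$. So the
iterates $P^j$ converge pointwise to a nonexpansive retraction of $X$ onto $C$.
\end{proof}

We can now state the nonlinear Hille--Yosida theorem for an arbitrary norm.

\begin{theo}\label{HY}
Let $X$ be superreflexive or, more generally, satisfy {\rm(H)}.
\ps{\rm(1)} If $A$ is $m$-accretive, then $\overline{\Dom A}$ is a nonexpansive retract of $X$, and $A$
generates a contraction semigroup on it.
\ps{\rm(2)} Every contraction semigroup on a nonexpansive retract of $X$ is generated by an
$m$-accretive operator.
\end{theo}

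\begin{proof}
For (1), combine Theorem \ref{CL} with Proposition \ref{retract}, applied to $C=\overline{\Dom A}$ and
$Q_k=(I+k^{-1}A)^{-1}$. Assertion (2) is Theorem \ref{gen} with $D=X$.
\end{proof}

Applying (2) to the identity semigroup, we obtain a description of the domains.

\begin{cor}
Let $X$ satisfy {\rm(H)}. A nonempty subset of $X$ is the closure of the domain of an $m$-accretive
operator if and only if it is a nonexpansive retract of $X$.
\end{cor}

\noindent\textit{Example.}
Reflexivity cannot be omitted from (H) in Theorem \ref{HY}. Let $X$ be the space of convergent
sequences with the supremum norm. It is isomorphic to $c_0$, whose norm is asymptotically uniformly
smooth. Define $Ax=(nx_n)$ for those $x\in X$ such that $(nx_n)\in X$. The resolvents
$z\mapsto(z_n/(1+\ld n))$ are nonexpansive and everywhere defined, so $A$ is $m$-accretive, and
$\overline{\Dom A}=c_0$. The sequence $(1,1,\dots)$ is at distance $1$ from each $2e_n$, where $e_n$ is
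the $n$th unit vector. Its image $y$ under a nonexpansive retraction onto $c_0$ would satisfy
$y_n\ge1$ for all $n$, which is impossible.

\end{document}
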